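\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem*{theorA}{Theorem~A}
\newtheorem*{corB}{Corollary~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem*{theorD}{Theorem~D}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Event{{\mathcal E}}
\def\Prob{{\mathbf P}}
\def\Q{{\mathbf Q}}
\def\E{{\mathbf E}}
\def\Var{{\mathbf{Var}}}
\def\G{{\mathcal G}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\eps{\varepsilon}

\title{The random Dvoretzky theorem for an arbitrary norm,\\ and controlled Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
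Let $X$ be $\R^n$ equipped with a norm, and let $k(X,\eps)$ be the largest dimension in which
a typical subspace of $X$ is $(1+\eps)$--spherical. Milman's theorem and its converse
describe this quantity for constant distortion. For small $\eps$, its order was known only
for special norms. In this paper, we determine $k(X,\eps)$ up to a universal constant multiple,
for every norm and every $\eps\in(0,1/3]$. The answer is a variational formula: a random
$k$--dimensional subspace reaches the same sets as a Brownian motion with an adapted drift
whose energy up to time $t<1$ is at most of order $k\log\frac{e}{1-t}$.
As a consequence, we classify the possible dependences on $\eps$ for Gaussian embeddings:
up to constants, they are the squares of non-decreasing concave functions.
The proof is based on a dimension-free two-sided estimate for the probability that
a Gaussian image of the sphere meets a given open set.
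\end{abstract}

\section{Introduction}\label{s:intro}

Let $X=(\R^n,\|\cdot\|)$ be a normed space, let $G$ be the standard Gaussian vector in $\R^n$,
and let $M$ be the median of $\|G\|$. A subspace $E$ is called {\it $(1+\eps)$--spherical}
if the maximum of $\|\cdot\|$ on the Euclidean unit sphere of $E$ is at most $1+\eps$ times its minimum.
Denote by $k(X,\eps)$ the largest $k\le n$ such that a uniformly distributed $k$--dimensional
subspace is $(1+\eps)$--spherical with probability at least $1/2$.
Such a subspace is the range of an $n\times k$ matrix $\G_k$ with i.i.d.\ standard Gaussian entries.
We also consider the largest $k\le n$, denoted by $k_G(X,\eps)$, for which the matrix itself is an almost
isometric embedding:
$$
\Prob\Big\{\max_{x\in S^{k-1}}\|\G_kx\|\le(1+\eps)\min_{x\in S^{k-1}}\|\G_kx\|\Big\}\ge\frac12.
$$
Below, the symbols $\lesssim$, $\gtrsim$ and $\simeq$ hide universal constant multiples only.

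Milman's proof \cite{Milman} of the theorem of Dvoretzky \cite{Dvoretzky}, as refined by
Gordon \cite{Gordon} and Schechtman \cite{S89}, shows that both dimensions are at least
$c\eps^2D(X)$, where $D(X):=M^2/\max_{S^{n-1}}\|y\|^2$. In the regime of constant distortion
the estimate can be reversed (Milman--Schechtman \cite{MS}, Huang--Wei \cite{HW}), so that
one parameter describes all norms.

For small $\eps$ this is no longer so. Schechtman \cite{S07} and Tikhomirov \cite{T14} proved that
$k(\ell_\infty^n,\eps)\simeq 1+\eps\log n/\log(1/\eps)$, and Paouris, Valettas and Zinn \cite{PVZ}
found several other types of behavior among the $\ell_p^n$--spaces. Lytova and Tikhomirov \cite{LT}
computed $\Var\|G\|_p$ for all $p$ and deduced that the dependence on $\eps$ changes abruptly near $p=2\log n$,
that is, under an almost isometric change of the norm; see \cite{Valettas} for another instability result.
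It was pointed out in \cite{LT} that for general norms the relation between $\eps$ and the dimension
is wide open. Further general results are lower bounds: in terms of the variance \cite{PV1},
or in terms of $n$ after a linear transformation \cite{T18,PV2}. We are not aware of an earlier two-sided
estimate valid for all norms. In the {\it existential} Dvoretzky theorem, the optimal worst-case order
$\log n/\log(1/\eps)$ was recently obtained by Klartag and Moshe \cite{KM}. Their subspaces are
drawn from a distribution adapted to the norm, so that result does not concern $k(X,\eps)$.

Here we solve the problem for an arbitrary norm. Let $(B_t)_{t\in[0,1]}$ be a standard Brownian motion in $\R^n$ on some
filtered probability space. A progressively measurable $\R^n$--valued process $u$ will be called a {\it $K$--drift} if,
almost surely,
\begin{equation}\label{eq:budget}
\int_0^t\|u_r\|_2^2\,dr\le K\log\frac{e}{1-t}\quad\mbox{for all }t\in[0,1).
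\end{equation}
We set $U:=\int_0^1u_r\,dr$ and say that the drift {\it reaches} a set $A$ when $B_1+U\in A$.
For an open set $A\subset\R^n$, let
$$
\K(A):=\inf\big\{K\ge1:\ \mbox{some $K$--drift reaches $A$ with probability at least }1/2\big\},
$$
with $\K(\emptyset):=\infty$. The filtered space is allowed to vary in this definition.

\begin{theorA}
Let $X=(\R^n,\|\cdot\|)$ be any normed space and let $\eps\in(0,1/3]$. Then
\begin{equation}\label{eq:A1}
k(X,\eps)\simeq\min\Big(n,\ \sup_{a>0}\K\Big\{y\ne0:\ \frac{\|y\|}{\|y\|_2}\notin[a,(1+\eps)a]\Big\}\Big),
\end{equation}
and
\begin{equation}\label{eq:A2}
k_G(X,\eps)\simeq\min\big(k(X,\eps),\,1+\eps^2n\big)\simeq\K\big\{y:\ \|y\|>(1+\eps)M\big\}.
\end{equation}
\end{theorA}

The same $\eps$ appears on both sides, and no assumption is made on the position of the unit ball.
The formula is variational, but $\K(A)$ can also be computed, up to constants, by an explicit recursion
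(Remark~\ref{r:recursion}). Its main advantage is that drifts, unlike subspaces, can be multiplied by scalars.
This leads to a complete list of the possible dependences on $\eps$.

\begin{corB}
For every $X$ and all $0<\eps\le\eps'\le1/3$ we have
\begin{equation}\label{eq:scaling}
k_G(X,\eps)\gtrsim(\eps/\eps')^2\,k_G(X,\eps'),
\end{equation}
and there is a non-decreasing concave function $\psi:(0,1/3]\to[1,\infty)$ with $k_G(X,\eps)\simeq\psi(\eps)^2$.
Conversely, for every such function $\psi$ and every $\eps_0\in(0,1/3)$ there is a normed space $X$ with
$k(X,\eps)\simeq k_G(X,\eps)\simeq\psi(\eps)^2$ for all $\eps\in[\eps_0,1/3]$.
\end{corB}

For $\eps'=1/3$, inequality \eqref{eq:scaling} amounts to the bound of Gordon and Schechtman.
The corollary says that their bound can be started from any level of distortion.
Next, we compare the dimension with more familiar parameters.

\begin{corC}
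Let $\eps\in(0,1/3]$, let $I(\eps):=-\log\Prob\{\|G\|>(1+\eps)M\}$, and let $b>0$ be such that the
gradient of $\|\cdot\|$ at $G$ has Euclidean length at least $b$ with probability at least $3/4$. Then
$$
\frac{I(\eps)}{\log(1/\eps)}\lesssim k_G(X,\eps)\lesssim
\min\Big(I(\eps),\ 1+\frac{\eps}{\log(1/\eps)}\,\frac{M^2}{b^2}\Big).
$$
\end{corC}

The left inequality is essentially Milman's net argument; the point is the converse.
If the norm is a maximum of linear functionals of equal Euclidean length, we get
$k_G(X,\eps)\lesssim1+\eps D(X)/\log(1/\eps)$. Thus the upper bound of \cite{T14} for the cube
holds for all such norms. The order of $I(\eps)$ does not determine the dimension
(Remark~\ref{r:tails}), and the truth may lie strictly between $I(\eps)/\log(1/\eps)$ and $I(\eps)$.
For instance, let $\|y\|$ be the sum of the $m$ largest among $|y_1|,\dots,|y_n|$, where $n/m$ exceeds a large
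universal constant, and let $\ell:=\log(n/m)$. We will show that
\begin{equation}\label{eq:kyfan}
k(X,\eps)\simeq k_G(X,\eps)\simeq
\begin{cases}1+\eps^2m\ell^2/\log\ell,&\mbox{if }\eps\le1/\ell;\\
1+\eps m\ell/\log(1/\eps),&\mbox{if }1/\ell\le\eps\le1/3.\end{cases}
\end{equation}

\bigskip

Theorem~A is derived from a statement in which convexity plays no role. For an open set $A\subset\R^n$, put
$$
p_k(A):=\Prob\big\{\G_kx\in A\mbox{ for some }x\in S^{k-1}\big\}.
$$
Let $t_j:=1-2^{-j}$, $j\ge0$, and let $\F_j$ be the $\sigma$-field generated by $B_{t_0},\dots,B_{t_j}$.
For $s\ge0$, call a random variable $L\ge0$ {\it admissible} if it vanishes outside the event $\{B_1\in A\}$ and
$$
\E(L\,|\,\F_j)\le\Lambda_j:=2^{js/2}\quad\mbox{for all }j\ge0.
$$
Let $h_s(A)\in[0,1]$ be the supremum of $\E L$ over admissible $L$. This quantity plays the role of
a Hausdorff content of codimension $s$, with Brownian histories in place of balls.

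\begin{theorD}
There are universal constants $C,c>0$ such that for every $n$ and every non-empty open set $A\subset\R^n$ the following holds.
\begin{itemize}
\item For all $k\ge2$ and $\theta\in(0,1]$,
\begin{equation}\label{eq:D}
c^k\,\theta\,h_{k-1-\theta}(A)\le p_k(A)\le C^k\,\theta^{-4}\,h_{k-1+\theta}(A).
\end{equation}
\item If $1\le k\le c\K(A)$ then $p_k(A)\le e^{-c\K(A)}$. If $k\ge C\K(A)$ then $p_k(A)\ge1-e^{-ck}$.
\end{itemize}
\end{theorD}

Let us describe the proof and its sources. The general scheme, a covering for the upper bound
and a Frostman measure with a second moment estimate for the lower bound, is classical; see
\cite{Mattila} for random subspaces, \cite{NV} for Gaussian processes and \cite{Lyons} for trees.
Gaussian Hausdorff measures of finite codimension were introduced in \cite{FP}.
When the scheme is run with Euclidean balls, its constants depend on $n$, which we cannot afford.
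We cover $A$ by means of a stopping time instead. In the upper bound, the usual approximation on a net
is replaced with a maximal inequality for the Segal--Bargmann holomorphic extension.
In the lower bound, we apply Nelson's hypercontractive inequality with a separate exponent on each time scale.
(Hypercontractivity was used to study the intersection of a set with a random subspace by Klartag and Regev \cite{KR}.)
The factors $c^k$ and $C^k$ are then absorbed into the dimension with the help of Borell's noise stability theorem.

The passage between densities and drifts is due to F\"ollmer \cite{Follmer}; see also \cite{BD,Lehec}.
Nested constraints such as \eqref{eq:budget} are familiar from the generalized random energy model \cite{BK}.
Control problems of a different form describe the empirical distributions of the coordinates of $\G_kx$
attainable by certain classes of algorithms when $k$ is proportional to $n$ \cite{MZ,HSS}.

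The paper is organized as follows. Section~\ref{s:prelim} contains notation, the comparison of drifts with
admissible variables, and an estimate for the effect of adding a column to $\G_k$.
The two inequalities in \eqref{eq:D} are proved in Sections~\ref{s:upper} and~\ref{s:lower}; the latter also
completes Theorem~D. Theorem~A is proved in Section~\ref{s:A}, and the corollaries and \eqref{eq:kyfan} in Section~\ref{s:cor}.

\section{Preliminaries}\label{s:prelim}

Letters $C,c,C_1,\dots$ stand for positive universal constants which may change from line to line,
and $\log$ is the natural logarithm. The indicator of an event or a set $\Event$ is $\chi_\Event$.
We write $\gamma$ for the standard Gaussian measure, $\Phi$ for the distribution function of a standard Gaussian variable $g$,
and $\sigma$ for the uniform probability measure on $S^{k-1}$. Clearly, $p_k(A)$ and $h_s(A)$ are non-decreasing in $k$ and $s$.

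The vectors $G_j:=2^{j/2}(B_{t_j}-B_{t_{j-1}})$, $j\ge1$, are independent standard Gaussian vectors,
and $B_1=\sum_j2^{-j/2}G_j$. Conditioning on $\F_\infty:=\sigma(G_1,G_2,\dots)$ preserves admissibility and expectation.
Hence $h_s(A)$ does not depend on the probability space, and admissible variables may be assumed to be functions of $(G_j)$.
The Cauchy--Schwarz inequality on the intervals $[t_{j-1},t_j]$ shows that every $K$--drift satisfies
\begin{equation}\label{eq:U}
\|U\|_2\le\int_0^1\|u_r\|_2\,dr\le\sum_{j\ge1}2^{-j/2}\sqrt{K(1+j)}\lesssim\sqrt K.
\end{equation}

For $\rho\in[-1,1]$, let $T_\rho f(y):=\E f(\rho y+\sqrt{1-\rho^2}\,G)$. On the $d$-th chaos, that is, the span of
the Hermite polynomials of total degree $d$, this operator is multiplication by $\rho^d$.
We use two classical results, valid in every dimension.

\begin{theor}[Nelson \cite{Nelson}]\label{t:nelson}
For $\rho\in[0,1]$ we have $\|T_\rho f\|_{L^2(\gamma)}\le\|f\|_{L^{1+\rho^2}(\gamma)}$.
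\end{theor}

\begin{theor}[Borell \cite{Borell}]\label{t:borell}
Let $f$ be the indicator of a set of Gaussian measure $\Phi(z)$, and let $g,g'$ be jointly Gaussian standard
variables with correlation $\rho\in[0,1]$. Then $\langle f,f-T_\rho f\rangle_{L^2(\gamma)}\ge\Prob\{g\le z<g'\}$.
\end{theor}

We also use Girsanov's theorem, the representation of Brownian martingales as stochastic integrals, and the maximal inequality for
the exponential supermartingale (see \cite{RY}). The last one reads
\begin{equation}\label{eq:expmart}
\Prob\Big\{\int_0^t\langle u,dB\rangle-\frac12\int_0^t\|u\|_2^2\le4\mbox{ for all }t\le1\Big\}\ge1-e^{-4}.
\end{equation}

\subsection{Drifts and admissible variables}

\begin{lemma}\label{l:drift-h}
Let $A$ be open and $K\ge1$. If some $K$--drift reaches $A$ with probability at least $1/10$, then $h_{2K}(A)\ge e^{-8K}$.
\end{lemma}
\begin{proof}
Since $A$ is open, we can set $u$ to zero after a deterministic time close to $1$ and keep the probability above $0.09$.
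The energy of $u$ is then bounded. Put
$$
Y_t:=B_t+\int_0^tu,\qquad Z_t:=\exp\Big(\int_0^t\langle u,dB\rangle+\frac12\int_0^t\|u\|_2^2\Big).
$$
By Girsanov's theorem, $Y$ is a Brownian motion under $d\Q:=Z_1^{-1}d\Prob$.
Let $\Event$ be the event in \eqref{eq:expmart}, let $\Event':=\Event\cap\{Y_1\in A\}$, and let $L:=e^{-4-K}Z_1\chi_{\Event'}$.
If $(\mathcal H_t)$ is the underlying filtration, then
$$
\E_\Q(L\,|\,\mathcal H_t)=e^{-4-K}Z_t\,\Prob(\Event'\,|\,\mathcal H_t)\le e^{-K}\exp\Big(\int_0^t\|u\|_2^2\Big)\le(1-t)^{-K},
$$
because the conditional probability vanishes unless the inequality in \eqref{eq:expmart} holds at time $t$.
Thus $L$ is admissible for $Y$ with $s=2K$, and $\E_\Q L\ge e^{-4-K}(0.09-e^{-4})\ge e^{-8K}$.
\end{proof}

\begin{lemma}\label{l:h-drift}
Let $s,\beta\ge0$. If $h_s(A)>e^{-\beta}$, then some $(4\beta+2s+33)$--drift reaches $A$ with probability at least $9/10$.
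\end{lemma}
\begin{proof}
We work with the Brownian filtration. Take an $\F_\infty$--measurable admissible $L$ with $\E L\ge e^{-\beta}$.
Let $Z:=e^{-4}+(1-e^{-4})L/\E L$ and $d\Q:=Z\,d\Prob$, so that $\Q\{B_1\in A\}\ge1-e^{-4}$.
Let $Z_t$ be the continuous martingale with terminal value $Z$. By independence of increments,
$Z_{t_j}=\E(Z\,|\,\F_j)\le e^\beta2^{js/2}$. The same bound then holds for $t\le t_j$, whence
$$
Z_t\le e^\beta\Big(\frac2{1-t}\Big)^{s/2},\quad t<1.
$$
Since $Z_t$ is strictly positive, there is a process $u$ with $\int_0^1\|u\|_2^2<\infty$ a.s.\ such that
$$
\log Z_t=\int_0^t\langle u,dB\rangle-\frac12\int_0^t\|u\|_2^2=\int_0^t\langle u,dW\rangle+\frac12\int_0^t\|u\|_2^2,
$$
where $W_t:=B_t-\int_0^tu$ is a Brownian motion under $\Q$. Apply \eqref{eq:expmart} to $W$ and $-u/2$.
With $\Q$--probability at least $1-e^{-4}$ we have $\int_0^t\langle u,dW\rangle\ge-8-\frac14\int_0^t\|u\|_2^2$ for all $t$, and so
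$$
\int_0^t\|u\|_2^2\le4\log Z_t+32<(4\beta+2s+33)\log\frac e{1-t},\quad t<1.
$$
Set $u$ to zero from the first time at which its energy attains the right hand side.
The resulting drift for $W$ reaches $A$ with $\Q$--probability at least $1-2e^{-4}>9/10$.
\end{proof}

\subsection{Adding a column}

Consider $L^2(\gamma)$ on the space of $n\times m$ matrices. For $v\in S^{m-1}$, let $\Pi_v$ be the
conditional expectation given $\G_m(I-vv^T)$. In this subsection, norms and scalar products of functions are those of $L^2(\gamma)$,
and $\E_v$ is the average over $S^{m-1}$.

\begin{lemma}\label{l:dirichlet}
For every $f\in L^2(\gamma)$ we have $\E_v\|f-\Pi_vf\|^2\ge\frac16\langle f,f-T_{e^{-1/m}}f\rangle$.
\end{lemma}
\begin{proof}
The operators involved preserve every chaos, so we may assume that $f$ lies in the $d$-th chaos, $d\ge1$, and $\|f\|=1$.
Let $\partial_{ia}$ be the derivative in the $(i,a)$-th entry, and let $\partial_{ia}^*$ be its adjoint. Recall that
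$\partial_{ia}\partial_{lb}^*-\partial_{lb}^*\partial_{ia}=\delta_{il}\delta_{ab}$, $\sum\|\partial_{ia}f\|^2=d$
and $\sum\|\partial_{ia}\partial_{lb}f\|^2=d(d-1)$. Put
$$
R_{ab}:=\sum_{i=1}^n\partial_{ia}^*\partial_{ib},\qquad N_v:=\sum_{a,b=1}^mv_av_bR_{ab}.
$$
By the commutation relation and the Cauchy--Schwarz inequality,
$$
\sum_{a,b}\|R_{ab}f\|^2=m\sum_{i,b}\|\partial_{ib}f\|^2+\sum_{i,l,a,b}\langle\partial_{la}\partial_{ib}f,\partial_{ia}\partial_{lb}f\rangle
\le md+d^2.
$$
We have $\sum_aR_{aa}f=df$. Hence $\E_v\langle f,N_vf\rangle=d/m$, and the formula for the fourth moments of $v$ gives
$$
\E_v\|N_vf\|^2=\frac{d^2+\sum_{a,b}\|R_{ab}f\|^2+\sum_{a,b}\langle R_{ab}f,R_{ba}f\rangle}{m(m+2)}\le\frac{3d(d+m)}{m^2}.
$$
The operator $N_v$ is symmetric and differentiates only in the variables $\G_mv$, so $N_v\Pi_v=0$ and
$\langle f,N_vf\rangle=\langle f-\Pi_vf,N_vf\rangle$. Another application of the Cauchy--Schwarz inequality yields
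$$
\E_v\|f-\Pi_vf\|^2\ge\frac{d}{3(d+m)}\ge\frac16\big(1-e^{-d/m}\big).
$$
\end{proof}

\begin{lemma}\label{l:boost}
There is a universal integer $C$ such that, for open $A$, the inequality $p_k(A)\ge e^{-k}$ implies $p_{Ck}(A)\ge1-e^{-k}$.
\end{lemma}
\begin{proof}
Write $p_m(A)=\Phi(z_m)$, and let $f$ be the indicator of the set of $n\times m$ matrices which map some unit vector into $A$.
Write $\G_{m+1}=(\G_m,G)$ and, for $v\in S^{m-1}$, set $\G':=\G_m(I-vv^T)+Gv^T$.
Then $\G'S^{m-1}\subset\G_{m+1}S^m$, and $\G_m,\G'$ are conditionally i.i.d.\ given $\G_m(I-vv^T)$. Therefore,
$$
p_{m+1}(A)-p_m(A)\ge\E f(\G')\big(1-f(\G_m)\big)=\|f-\Pi_vf\|^2.
$$
By Lemma~\ref{l:dirichlet} and Theorem~\ref{t:borell}, the left hand side is at least $\frac16\Prob\{g\le z_m<g'\}$,
where $g'=e^{-1/m}g+\sqrt{1-e^{-2/m}}\,g''$ with $g''$ independent of $g$. This probability is an even function of $z_m$.
If $0\le z\le2\sqrt m$, the conditions $z-m^{-1/2}\le g\le z$ and $g''>4$ imply $g'>z$. We get
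$$
\Phi(z_{m+1})-\Phi(z_m)\gtrsim m^{-1/2}\,\Phi'(z_m)\quad\mbox{whenever }|z_m|\le2\sqrt m.
$$
For such $z_m$ we have $\Phi'\le e^2\Phi'(z_m)$ on $[z_m,z_m+m^{-1/2}]$, so $z_{m+1}\ge z_m+cm^{-1/2}$.
The sequence $(z_m)$ is non-decreasing and $z_k\ge-2\sqrt k$. Summing over $m\ge k$, we see that it exceeds $2\sqrt k$
by the time $m=Ck$. It remains to note that $\Phi(2\sqrt k)\ge1-e^{-k}$.
\end{proof}

\section{Upper bounds for the hitting probability}\label{s:upper}

If two points of $S^{k-1}$ are at distance $\delta$, their images under $\G_k$ are at distance about $\delta\sqrt n$.
A Lipschitz approximation on a net thus requires a mesh depending on $n$.
The next lemma shows that, after smoothing with noise of size $\delta$, every function behaves as if a $\delta$--net were sufficient.

\begin{lemma}[Maximal inequality]\label{l:max}
Let $f\in L^2(\R^n,\gamma)$, $\rho\in[0,1)$ and $\delta:=\sqrt{1-\rho^2}$. Then
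$$
\E\sup_{x\in S^{k-1}}|T_\rho f(\G_kx)|^2\le40^k\,\delta^{1-k}\,\|f\|_{L^2(\gamma)}^2.
$$
\end{lemma}
\begin{proof}
Convergence of $f$ in $L^2(\gamma)$ implies pointwise convergence of $T_\rho f$. By Fatou's lemma, we may therefore assume that $f$ is
a polynomial of norm one. Define polynomials $H_a(y,t)$ by $\exp(\lambda y-\lambda^2t/2)=\sum_aH_a(y,t)\lambda^a/a!$, and write
$f(y)=\sum_\alpha c_\alpha\prod_iH_{\alpha_i}(y_i,1)$, where $\sum_\alpha\alpha!\,c_\alpha^2=1$. For $z\in\C^k$, set
$$
F(z):=\sum_\alpha c_\alpha\prod_{i=1}^nH_{\alpha_i}\big((\G_kz)_i,\,z\cdot z\big),\qquad z\cdot z:=z_1^2+\dots+z_k^2.
$$
This is a random holomorphic polynomial. The generating function shows that $F(\rho x)=T_\rho f(\G_kx)$ for $x\in S^{k-1}$.
Further, for real $\lambda,\mu$,
$$
\E\exp\Big(\lambda(\G_kz)_i-\frac{\lambda^2}2z\cdot z+\mu(\G_k\bar z)_i-\frac{\mu^2}2\bar z\cdot\bar z\Big)=\exp\big(\lambda\mu\|z\|_2^2\big).
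$$
Comparing coefficients and using independence of the rows, we get, for $z$ in the open unit ball $\mathbb B$ of $\C^k$,
\begin{equation}\label{eq:holo}
\E|F(z)|^2=\sum_\alpha\alpha!\,c_\alpha^2\,\|z\|_2^{2|\alpha|}\le1.
\end{equation}

Fix $x_0\in S^{k-1}$ and put $a:=\rho x_0$. By \cite[Theorem~2.2.2]{Rudin}, there is a holomorphic involution $\omega$ of $\mathbb B$ with
$$
1-\|\omega(z)\|_2^2=\frac{(1-\|a\|_2^2)(1-\|z\|_2^2)}{|1-\langle z,a\rangle|^2}.
$$
If $x\in S^{k-1}$ and $\|x-x_0\|_2\le\delta/2$, then $1-\rho^2\langle x,x_0\rangle\le9\delta^2/8$, and so $w:=\omega(\rho x)$ satisfies $\|w\|_2<1/2$.
The function $|F\circ\omega|^2$ is subharmonic. Averaging it over the ball of radius $1/2$ around $w$, we obtain
$$
|F(\rho x)|^2=|F(\omega(w))|^2\le\frac{4^k}{{\rm vol}(\mathbb B)}\int_{\mathbb B}|F(\omega(z))|^2\,dz.
$$
The right hand side does not depend on $x$, and its expectation is at most $4^k$ by \eqref{eq:holo}.
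Finally, comparing volumes in the shell $\{1-\delta/4\le\|x\|_2\le1+\delta/4\}$, we find a $\delta/2$--net in $S^{k-1}$
with at most $2k(5/\delta)^{k-1}$ points. Summation over the net gives the result.
\end{proof}

\begin{prop}\label{p:upper}
For open $A$, $k\ge2$ and $\theta\in(0,1]$ we have $p_k(A)\lesssim40^k\theta^{-4}h_{k-1+\theta}(A)$.
\end{prop}
\begin{proof}
Let $s:=k-1+\theta$, assume that $A\neq\emptyset$, and fix $J\ge1$. Define, backwards in $j=J,\dots,0$,
\begin{equation}\label{eq:recursion}
V_{J+1}:=\Lambda_{J+1}\chi_{\{B_1\in A\}},\qquad W_j:=\E(V_{j+1}\,|\,\F_j),\qquad V_j:=\min(\Lambda_j,W_j).
\end{equation}
All $W_j$ are positive. The variable $L:=V_{J+1}\prod_{j=0}^J(V_j/W_j)$ is at most $\Lambda_{J+1}$, and for $j\le J$ it satisfies
$\E(L\,|\,\F_j)=V_j\prod_{i<j}(V_i/W_i)\le\Lambda_j$. So $L$ is admissible and $V_0=\E L\le h_s(A)$.

Let $\tau$ be the first $j\le J$ with $W_j\ge\Lambda_j$, and let $\tau:=J+1$ if there is none.
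Since $V_j=W_j$ for $j<\tau$, we have $V_0=\E V_\tau$. In other words,
\begin{equation}\label{eq:cover}
\sum_{j=0}^J\Lambda_j\Prob\{\tau=j\}+\Lambda_{J+1}\Prob\{\tau=J+1,\ B_1\in A\}\le h_s(A)\le1.
\end{equation}
For $j\le J$, let $\varphi_j(y):=\Prob(\tau=j\,|\,B_1=y)$. By the Markov property, we may take
$\varphi_j=T_{\sqrt{t_j}}f_j$, where $f_j(y):=\Prob(\tau=j\,|\,B_{t_j}=\sqrt{t_j}\,y)$; for $j=0$ both functions are constant.
As $\|f_j\|_{L^2(\gamma)}^2\le\Prob\{\tau=j\}$, Lemma~\ref{l:max} and Markov's inequality give
$$
\Prob\Big\{\sup_{x\in S^{k-1}}\varphi_j(\G_kx)>\frac1{4(j+1)^2}\Big\}\le16(j+1)^4\,40^k\,2^{-j\theta/2}\Lambda_j\Prob\{\tau=j\}.
$$
Put $\varphi:=\sum_{j\le J}\varphi_j$. Since $\sum_j\frac1{4(j+1)^2}<\frac12$ and $(j+1)^42^{-j\theta/2}\lesssim\theta^{-4}$, relation \eqref{eq:cover} implies
$$
\Prob\Big\{\sup_{x\in S^{k-1}}\varphi(\G_kx)>\frac12\Big\}\le C\,40^k\theta^{-4}h_s(A).
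$$
The remaining set $A':=\{y\in A:\varphi(y)\le1/2\}$ is small: again by \eqref{eq:cover},
$$
\gamma(A')\le2\int_A(1-\varphi)\,d\gamma=2\Prob\{\tau=J+1,\ B_1\in A\}\le2/\Lambda_{J+1}.
$$
Let $\zeta:=\sigma\{x:\G_kx\in A\}$ and $\eta>0$. If $\zeta>\eta$, then either $\varphi(\G_kx)>1/2$ for some $x$, or $\sigma\{x:\G_kx\in A'\}>\eta$. Hence
$$
\Prob\{\zeta>\eta\}\le C\,40^k\theta^{-4}h_s(A)+\frac2{\eta\Lambda_{J+1}}.
$$
Let $J\to\infty$ and then $\eta\to0$. Since $A$ is open, $p_k(A)=\Prob\{\zeta>0\}$, and we are done.
\end{proof}

\begin{rem}\label{r:recursion}
For $s>0$, the number $V_0$ in \eqref{eq:recursion} tends to $h_s(A)$ as $J\to\infty$.
Indeed, a bounded admissible $L$ is at most $V_{J+1}$ for large $J$, and then $\E(L\,|\,\F_j)\le V_j$ for $j\le J$ by backward induction.
Each $V_j$, $j\le J$, is a function of $B_{t_j}$, so $h_s(A)$ is obtained from $\chi_A$ by alternating Gaussian convolutions and truncations.
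By Lemmas~\ref{l:drift-h} and~\ref{l:h-drift}, $\K(A)$ is equivalent to the least integer $s\ge1$ with $h_s(A)\ge e^{-s}$.
\end{rem}

\section{Lower bounds for the hitting probability}\label{s:lower}

An admissible variable may have arbitrarily large $L^r$--norm for every $r>1$, so a single application of
Theorem~\ref{t:nelson} is of no use. However, the late increments contribute little to $B_1$.
A small noise added to $B_1$ can therefore be realized as a strong noise on all of them.

\begin{lemma}\label{l:noise}
Let $L$ be bounded and admissible with a parameter $s\ge0$, and let $w(y):=\E(L\,|\,B_1=y)$. Then
$$
\|T_\rho w\|_{L^2(\gamma)}^2\le\Big(\frac{128}{1-\rho^2}\Big)^{s/2}\,\E L,\qquad\rho\in[0,1).
$$
\end{lemma}
\begin{proof}
We assume that $L$ is a function of $(G_j)$. Let $m\ge1$ be the least integer with $2^m\ge2/(1-\rho^2)$, and define $d_j>0$ by
$$
d_j^2:=\min\big(1,2^{-(j-m)/2}\big),\quad j\ge1.
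$$
The numbers $b_j:=\rho\,2^{-j/2}/d_j$ satisfy $\sum_jb_j^2=\rho^2(1+\sqrt2\cdot2^{-m})\le\rho^2(2-\rho^2)\le1$.
Take new independent standard Gaussian vectors $G_0'',G_1'',\dots$, and put
$$
G_j':=d_jG_j+\sqrt{1-d_j^2}\,G_j'',\qquad Y:=\sum_{j\ge1}b_jG_j'+\Big(1-\sum_{j\ge1}b_j^2\Big)^{1/2}G_0''.
$$
Then $Y$ is a standard Gaussian vector, and $Y-\rho B_1$ is independent of $(G_j)$. Thus $T_\rho w(Y)=\E(L\,|\,Y)$.
Writing $L_J:=\E(L\,|\,\F_J)$, viewed as a function of $G_1,\dots,G_J$, we get
\begin{equation}\label{eq:factor}
\|T_\rho w\|_{L^2}\le\big\|\E(L\,|\,G_1',G_2',\dots)\big\|_{L^2}=\lim_{J\to\infty}\big\|(T_{d_1}\otimes\dots\otimes T_{d_J})L_J\big\|_{L^2}.
\end{equation}

Fix $J$. Let $r_j:=1+d_j^2$ for $j\le J$ and $r_{J+1}:=1$, so that $2=r_1\ge r_2\ge\dots\ge r_{J+1}$. Define
$$
N_J:=L_J,\qquad N_{j-1}:=\E\big(N_j^{r_j}\,|\,\F_{j-1}\big)^{1/r_j}.
$$
For a function $F$ of two Gaussian vectors, Minkowski's inequality and Theorem~\ref{t:nelson} give
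$\|(T_{d_1}\otimes I)F\|_{L^2}\le\|T_{d_1}\widetilde F\|_{L^2}\le\|\widetilde F\|_{L^{r_1}}$, where $\widetilde F(y):=\|F(y,\cdot)\|_{L^2}$.
By induction on the number of variables, the last norm in \eqref{eq:factor} is at most $N_0$.

We claim that $N_j\le a_jL_j^{1/r_{j+1}}$, where $a_J:=1$ and $a_{j-1}:=a_j\Lambda_j^{1/r_{j+1}-1/r_j}$.
This is clear for $j=J$. If it holds for $j$, then $L_j\le\Lambda_j$ implies
$$
N_j^{r_j}\le a_j^{r_j}\Lambda_j^{r_j/r_{j+1}-1}L_j=a_{j-1}^{r_j}L_j,
$$
and conditioning on $\F_{j-1}$ gives the claim for $j-1$. In particular, $N_0^2\le a_0^2\,\E L$. Summation by parts yields
$$
\log_2a_0^2=s\sum_{j=1}^Jj\Big(\frac1{r_{j+1}}-\frac1{r_j}\Big)=s\sum_{j=1}^J\frac{d_j^2}{1+d_j^2}
\le s\Big(\frac m2+\sum_{i\ge1}2^{-i/2}\Big)\le\frac{s(m+5)}2.
$$
As $2^m\le4/(1-\rho^2)$, the lemma follows.
\end{proof}

\begin{prop}\label{p:lower}
For open $A$, $k\ge2$ and $\theta\in(0,1]$ we have $p_k(A)\ge c^k\theta\,h_{k-1-\theta}(A)$.
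\end{prop}
\begin{proof}
Let $s:=k-1-\theta$ and let $L$ be bounded and admissible, with $\E L>0$. Choose a non-negative version of $w(y)=\E(L\,|\,B_1=y)$ which vanishes
outside $A$, and put $S:=\int w(\G_kx)\,d\sigma(x)$. Then $\E S=\E L$. If $q=\langle x,x'\rangle\in(-1,1)$, the chaos expansion
and Lemma~\ref{l:noise} give
$$
\E\,w(\G_kx)w(\G_kx')=\langle w,T_qw\rangle\le\big\|T_{\sqrt{|q|}}w\big\|_{L^2}^2\le16^s(1-q^2)^{-s/2}\,\E L.
$$
Under $\sigma\otimes\sigma$, the density of $q$ is at most $C\sqrt k\,(1-q^2)^{(k-3)/2}$. Therefore,
$$
\E S^2\lesssim16^s\sqrt k\,\E L\int_{-1}^1(1-q^2)^{\theta/2-1}\,dq\lesssim\frac{16^k\sqrt k}\theta\,\E L.
$$
We conclude that $p_k(A)\ge\Prob\{S>0\}\ge(\E S)^2/\E S^2\ge c^k\theta\,\E L$.
Truncation preserves admissibility, so the supremum of $\E L$ over bounded admissible $L$ is $h_s(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~D]
Propositions~\ref{p:upper} and~\ref{p:lower} give \eqref{eq:D}. We now prove two implications, in which $K\ge1$.

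{\it (a) If some $K$--drift reaches $A$ with probability at least $1/10$, then $p_k(A)\ge1-e^{-ck}$ for all $k\ge CK$.}
Indeed, Lemma~\ref{l:drift-h} and \eqref{eq:D} with $\theta=1$ give $p_{\lceil2K\rceil+2}(A)\ge e^{-C_1K}$, where we may take $C_1\ge5$.
Hence $p_m(A)\ge e^{-m}$ for every $m\ge C_1K$, and Lemma~\ref{l:boost} applies to each such $m$.

{\it (b) If $p_k(A)\ge e^{-K}$ for some $k\le K$, then some $CK$--drift reaches $A$ with probability at least $9/10$.}
Indeed, \eqref{eq:D} gives $h_{k+1}(A)\ge C^{-k-1}p_{k+1}(A)>e^{-C_2K}$, and Lemma~\ref{l:h-drift} applies.

As $p_1(A)>0$, implication (b) shows that $\K(A)<\infty$. The second part of the theorem follows from (a) with $K=2\K(A)$
and from (b) with $K=c\K(A)$.
\end{proof}

Combining (a) and (b), we see that the level $1/2$ in the definition of $\K$ is immaterial.

\begin{cor}\label{c:K}
Let $A,A'$ be non-empty open sets.

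(i) If $K\ge1$ and some $K$--drift reaches $A$ with probability at least $1/10$, then $\K(A)\lesssim K$.

(ii) Some $C\K(A)$--drift reaches $A$ with probability at least $9/10$.

(iii) $\K(A\cup A')\simeq\min(\K(A),\K(A'))$.
\end{cor}
\noindent Here (iii) follows from (i), since a drift which reaches $A\cup A'$ with probability $1/2$ reaches one of the two sets
with probability at least $1/4$. It holds trivially if one of the sets is empty.

\section{Proof of Theorem~A}\label{s:A}

Let $f$ be a positive, even, continuous function on $\R^n\setminus\{0\}$. Denote by $d(f,\eps)$ the largest $k\le n$ such that
$\max_xf(\G_kx)\le(1+\eps)\min_xf(\G_kx)$ with probability at least $1/2$, where $x$ runs over $S^{k-1}$. Note that $d(f,\eps)\ge1$. Put
$$
A_a:=\{y\ne0:\ f(y)\notin[a,(1+\eps)a]\},\qquad\K(f,\eps):=\sup_{a>0}\K(A_a).
$$

\begin{lemma}\label{l:f}
For every $\eps>0$ we have $d(f,\eps)\simeq\min(n,\K(f,\eps))$.
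\end{lemma}
\begin{proof}
If $1\le k\le\min(n,c\K(A_a))$ for some $a$, then $p_k(A_a)\le1/e$ by Theorem~D, and so $d(f,\eps)\ge k$. This gives the lower bound.

For the upper bound, we may assume that $d:=d(f,\eps)\ge2$. Let $\G',\G''$ be two disjoint blocks of $l:=\lfloor d/2\rfloor$ columns of $\G_d$.
By symmetry, with probability at least $1/4$ the event defining $d$ occurs and, in addition,
$a:=\min_xf(\G''x)\le\min_xf(\G'x)$. In that case $\G'S^{l-1}$ misses $A_a$.
Since $a$ is independent of $\G'$, there is a non-random $a$ with $p_l(A_a)\le3/4$. Theorem~D gives $l\lesssim\K(A_a)$.
\end{proof}

For $f=\|\cdot\|/\|\cdot\|_2$, the lemma is exactly \eqref{eq:A1}. Convexity enters only in the proof of \eqref{eq:A2}. For $\eps>0$, set
$$
\kappa(\eps)=\kappa(X,\eps):=\K\{y:\|y\|>(1+\eps)M\}.
$$
This is a non-decreasing function of $\eps$. Recall that the distribution of $\|G\|$ has no atoms.

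\begin{lemma}\label{l:kappa}
For every normed space $X=(\R^n,\|\cdot\|)$ we have:

(i) $\kappa(\lambda\eps)\lesssim\lambda^2\kappa(\eps)$ for all $\eps>0$ and $\lambda\ge1$;

(ii) $1+\eps^2D(X)\lesssim\kappa(\eps)\lesssim1+\eps^2n$ for all $\eps>0$;

(iii) $\K(\|\cdot\|,\eps)\simeq\kappa(\eps)$ for all $\eps\in(0,1]$.
\end{lemma}
\begin{proof}
We use Corollary~\ref{c:K} throughout. There is a $C\kappa(\eps)$--drift $u$ such that, with probability at least $2/5$,
\begin{equation}\label{eq:both}
\|B_1+U\|>(1+\eps)M\quad\mbox{and}\quad\|B_1\|\le M.
\end{equation}
On this event, $\|B_1+\lambda U\|\ge\lambda\|B_1+U\|-(\lambda-1)\|B_1\|>(1+\lambda\eps)M$.
Since $\lambda u$ is a $C\lambda^2\kappa(\eps)$--drift, we get (i).

On the event \eqref{eq:both} we also have $\|U\|>\eps M$, and \eqref{eq:U} gives the lower bound in (ii).
For the upper bound, let $u_t:=4\eps B_{1/2}$ for $t\ge1/2$ and $u_t:=0$ before. Then $B_1+U$ is distributed as
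$\sqrt{1+2\eps+2\eps^2}\,G$, so its norm exceeds $(1+\eps)M$ with probability at least $1/2$.
Setting $u$ to zero when $\|B_{1/2}\|_2^2>2n$, we lose probability at most $1/4$ and obtain a $16\eps^2n$--drift.

For (iii), consider the sets $A_a$ for $f=\|\cdot\|$. If $a\ge M$ then $\gamma(A_a)\ge1/2$ and $\K(A_a)=1$.
If $a<M$ then $A_a\supset\{\|y\|>(1+\eps)M\}$. Thus $\K(\|\cdot\|,\eps)\le\kappa(\eps)$.
On the other hand, for $a=(1-\eps/3)M$ the set $A_a$ is contained in the union of
$$
A^+:=\{\|y\|>(1+\eps/3)M\}\quad\mbox{and}\quad A^-:=\{\|y\|<(1-\eps/3)M\}.
$$
If $u$ reaches $A^-$ and $\|B_1\|\ge M$, then $-u$ reaches $A^+$, because $\|B_1-U\|\ge2\|B_1\|-\|B_1+U\|$.
Hence $\K(A^+)\lesssim\K(A^-)$, and so $\K(A_a)\gtrsim\K(A^+)=\kappa(\eps/3)\gtrsim\kappa(\eps)$.
\end{proof}

Let $\eps\le1/3$. By Lemmas~\ref{l:f} and~\ref{l:kappa},
$$
k_G(X,\eps)=d(\|\cdot\|,\eps)\simeq\min(n,\kappa(\eps))\simeq\kappa(\eps).
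$$
It remains to compare $\kappa(\eps)$ with $k(X,\eps)$. If each of two positive numbers is confined to an interval with ratio of endpoints $1+\eps$,
then their product and their quotient are confined to intervals with ratio $1+3\eps$. Corollary~\ref{c:K}(iii) therefore gives
$$
\K(f_1f_2^{\pm1},3\eps)\gtrsim\min\big(\K(f_1,\eps),\K(f_2,\eps)\big).
$$
As $D(\ell_2^n)\simeq n$, Lemma~\ref{l:kappa} shows that $\K(\|\cdot\|_2,\eps)\simeq1+\eps^2n$. For $f:=\|\cdot\|/\|\cdot\|_2$ we obtain
\begin{align*}
\kappa(\eps)&\gtrsim\kappa(3\eps)\gtrsim\min\big(\K(f,\eps),1+\eps^2n\big),\\
\K(f,\eps)&\gtrsim\min\big(\kappa(\eps/3),1+\eps^2n/9\big)\gtrsim\kappa(\eps).
\end{align*}
Together with $\kappa(\eps)\lesssim1+\eps^2n\le2n$ and \eqref{eq:A1}, this yields $\kappa(\eps)\simeq\min(k(X,\eps),1+\eps^2n)$.
Theorem~A is proved.

\section{Proofs of Corollaries~B and~C}\label{s:cor}

\begin{proof}[Proof of Corollary~B]
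Inequality \eqref{eq:scaling} follows from \eqref{eq:A2} and Lemma~\ref{l:kappa}(i). The function
$$
\psi(\eps):=\inf_{t>0}\,(1+\eps/t)\sqrt{\kappa(t)}
$$
is concave, non-decreasing and at least $1$. Taking $t=\eps$, we get $\psi\le2\sqrt\kappa$.
Monotonicity of $\kappa$ and Lemma~\ref{l:kappa}(i) give $\psi\gtrsim\sqrt\kappa$.

Conversely, given $\psi$ and $\eps_0$, define a norm on $\R\times\R^N$ by
$$
\|(y_0,y)\|:=\max\Big(\frac{\|y\|_2}{\sqrt N},\ \sup_{\eps_0\le t\le1/3}\Big[(1-t)\frac{\|y\|_2}{\sqrt N}+\frac{t\,|y_0|}{\psi(t)}\Big]\Big).
$$
When $\|y\|_2=\sqrt N$, it equals $1+F(|y_0|)$, where $F(r):=\sup_{\eps_0\le t\le1/3}t\,(r/\psi(t)-1)_+$.
Fix $k\ge2$, and let $R_k$ be the Euclidean length of the row of $\G_k$ which corresponds to $y_0$.
As $N\to\infty$, all singular values of the remaining $N\times k$ block, divided by $\sqrt N$, tend to $1$ in probability.
Hence both the distortion of $\G_k$ and the distortion of its range differ from $1+F(R_k)$ by a quantity tending to zero in probability.

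Let $\eps\in[\eps_0,1/3]$. Since $\psi(t)$ and $t/\psi(t)$ are non-decreasing, we have $F(r)\le\eps/2$ for $r\le\psi(\eps)/2$.
Also, $F(r)\ge2\eps$ for $r\ge3\psi(\eps)$. With probability at least $3/4$, the variable $R_k$ lies in the first range if $k\le\psi(\eps)^2/16$,
and in the second range if $k=\lceil C\psi(\eps)^2\rceil$. Only finitely many values of $k$ are involved.
So, for one large $N$, all the approximation errors are below $\eps_0/2$ with probability at least $9/10$, and both dimensions are
equivalent to $\psi(\eps)^2$ on $[\eps_0,1/3]$.
\end{proof}

\begin{proof}[Proof of Corollary~C]
By \eqref{eq:A2}, it is enough to estimate $\kappa(\eps)$. Let $A:=\{\|y\|>(1+\eps)M\}$.
We have $p_1(A)\ge e^{-I(\eps)}$ and $I(\eps)\ge\log2$. Implication (b) in the proof of Theorem~D gives $\kappa(\eps)\lesssim I(\eps)$.

Next, suppose that $(5/\eps)^ke^{-I(\eps)}\le1/2$. With probability at least $1/2$ we have $\|\G_kx\|\le(1+\eps)M$ on an $\eps/2$--net,
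and hence $\|\G_kx\|\le\frac{1+\eps}{1-\eps/2}M\le(1+2\eps)M$ on all of $S^{k-1}$.
By Theorem~D, $k\lesssim\kappa(2\eps)\lesssim\kappa(\eps)$. As $\kappa\ge1$, this proves the lower bound.

Finally, let $w$ be the gradient of the norm at $B_{1-\eps}$. Put $u_t:=\frac{2M}b\frac w{\|w\|_2}$ for $t\ge1-\eps$, and $u_t:=0$ before.
The total energy is $4\eps M^2/b^2$, and it is spent after time $1-\eps$. So $u$ is a $K$--drift with $K=1+4\eps M^2/(b^2\log(1/\eps))$.
With probability at least $1/8$ we have simultaneously $\|B_{1-\eps}\|\ge(1-\eps)M$, $\|w\|_2\ge b$ and $\langle w,B_1-B_{1-\eps}\rangle>0$.
Since $w$ is a norming functional for $B_{1-\eps}$, on this event
$$
\|B_1+U\|\ge\langle w,B_1+U\rangle>(1-\eps)M+2\eps M=(1+\eps)M.
$$
It remains to apply Corollary~\ref{c:K}(i).
\end{proof}

\begin{rem}\label{r:tails}
For the norms built in the proof of Corollary~B, with $N$ large, we have $I(\eps)\simeq\psi(\eps)^2$ on $[\eps_0,1/3]$.
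The lower bound is in Corollary~C, and the upper bound follows from $\Prob\{|g|\ge3\psi(\eps)\}\ge e^{-C\psi(\eps)^2}$.
With $\psi(\eps)^2=1+\eps\log n$, the tail exponent has the same order as for $\ell_\infty^n$ (see \cite{S07}),
but the factor $\log(1/\eps)$ is absent from the dimension.
\end{rem}

\begin{proof}[Proof of \eqref{eq:kyfan}]
Define $\xi$ by $\Prob\{|g|>\xi\}=m/n$; then $\xi^2\simeq\ell$ and $\xi\ge4$. A binomial variable with integer mean $m$ has median $m$, so $M\ge m\xi$.
We have $\|G\|\le m\xi+\sum_i(|g_i|-\xi)_+$ and $\Prob\{|g|>\xi+t\}\le\frac mne^{-\xi t}$ for $t\ge0$.
The latter gives $\E\exp(\frac\xi2(|g|-\xi)_+)\le1+\frac mn$, whence
$$
\Prob\{\|G\|>m\xi+t\}\le\exp(m-\xi t/2).
$$
Thus $M\simeq m\xi$, and $I(\eps)\ge\eps m\xi^2/4$ for $\eps\ge\eps_1:=4/\xi^2$.
Corollary~C with $b=\sqrt m$ now gives $\kappa(\eps)\simeq1+\eps m\ell/\log(1/\eps)$ on $[\eps_1,1/3]$.
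For $\eps<\eps_1$, Lemma~\ref{l:kappa}(i) gives $\kappa(\eps)\gtrsim1+\eps^2m\ell^2/\log\ell$.

To reverse the last bound, we may assume that $m$ exceeds a large constant, since otherwise $\kappa(\eps)\le\kappa(\eps_1)\lesssim1$.
Define $\xi'$ by $\Prob\{|g|>\xi'\}=m/(2n)$, put $\eta:=(\xi')^{-2}\simeq1/\ell$, and let
$$
J:=\big\{i\le n:\ (B_{1-\eta})_i>\sqrt{1-\eta}\,\xi'\big\},\qquad\E|J|=m/4.
$$
Given $i\in J$, the probability that $(B_1)_i>\xi'$ is at least $\Prob\{g>1\}>0.15$, and the probability that $(B_1)_i<0$ is at most $\Prob\{g>15\}$.
By Chebyshev's and Markov's inequalities, with probability at least $9/10$ all of the following hold: $|J|\le m$;
at most $m$ coordinates of $B_1$ exceed $\xi'$ in absolute value; at least $m/30$ indices $i\in J$ have $(B_1)_i>\xi'$;
and at most $m/60$ indices $i\in J$ have $(B_1)_i<0$. On this event the gradient $w$ of the norm at $B_1$ satisfies $\sum_{i\in J}w_i\ge m/60$.

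Let $u_t:=\frac{120\,\eps M}{\eta m}\sum_{i\in J}e_i$ if $t\ge1-\eta$ and $|J|\le m$, and $u_t:=0$ otherwise.
With probability at least $2/5$,
$$
\|B_1+U\|\ge\|B_1\|+\langle w,U\rangle\ge(1+2\eps)M.
$$
The energy of $u$ is at most $C\eps^2M^2/(\eta m)\lesssim\eps^2m\ell^2$, and it is spent after time $1-\eta$.
Corollary~\ref{c:K}(i) gives $\kappa(\eps)\lesssim1+\eps^2m\ell^2/\log\ell$.
The two expressions in \eqref{eq:kyfan} are equivalent for $\eps\simeq1/\ell$, so the formula for $k_G(X,\eps)$ follows.

In particular, $\kappa(\eps)\lesssim1+\eps^2m\ell^2$ for all $\eps\le1/3$. If $n/m$ and $\eps^2n$ exceed large universal constants,
this is a small multiple of $\eps^2n$, and \eqref{eq:A2} gives $k(X,\eps)\simeq\kappa(\eps)$.
For smaller $\eps$, both quantities are of order $1$ by monotonicity.
\end{proof}

\end{document}
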